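\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Dimension of linear systems with few fat points:\\
a Horace method run from both ends}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract}: We prove an exact interpolation theorem for Laurent
polynomials supported on a sheared parallelogram. It computes the dimension
of linear systems with very few general base points of unbounded
multiplicity. In the plane, it gives the
Segre--Harbourne--Gimigliano--Hirschowitz conjecture for the systems of
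degree $3h+c$ with multiplicities $(h+c,h^8,m^s)$, $m\le 2h$, except possibly
when the virtual projective dimension is zero. For $s=1$ these systems have
ten points. On a general polarized abelian surface of any type, it shows that
any even number of general points of equal multiplicity imposes conditions of
maximal rank on every multiple of the polarization. It also proves the
conjecture of De Volder and Laface for equal multiplicities on K3 surfaces of
degree divisible by four, outside an explicit interval of virtual dimensions.

\section{Introduction by an example}

We work over $\CC$. Is there a plane curve of degree $13$ with multiplicity
$5$ at one general point and multiplicity $4$ at nine others? There are $105$
coefficients and $15+90$ conditions, so the expected answer is no. Here is a
proof whose length does not depend on the size of the numbers.

Set one of the quadruple points aside. The other nine points can be
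specialized so that their blow-up resolves the quotient of an elliptic ruled
surface by an involution $(x,y)\mapsto(x^{-1},y^{-1})$. On the ruled surface,
the equation of our curve becomes a combination of theta functions, and the
tenth point becomes a \emph{pair} of quadruple points.

When the elliptic curve acquires a node, the theta functions tend to
combinations of the monomials $x^ay^j$ with $|j|\le4$ and $|a-\alpha j|\le1$.
The slope $\alpha$ depends on how the ruled surface degenerates, and we may
choose it freely. With $\alpha=5/9$ we get the following exponents, where $a$
is horizontal and the last line counts the points in each column.
$$
\begin{array}{ccccccc}
 & & & & &\bullet&\bullet\\[-1.5mm]
 & & & &\bullet&\bullet& \\[-1.5mm]
 & & & &\bullet&\bullet& \\[-1.5mm]
 & & &\bullet&\bullet& & \\[-1.5mm]
 & &\bullet&\bullet&\bullet& & \\[-1.5mm]
 & &\bullet&\bullet& & & \\[-1.5mm]
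 &\bullet&\bullet& & & & \\[-1.5mm]
 &\bullet&\bullet& & & & \\[-1.5mm]
\bullet&\bullet& & & & & \\ \hline
1&3&4&3&4&3&1
\end{array}
$$
Add one monomial to the middle column. We then have $20$ monomials and $20$
conditions. The staircase of a quadruple point has slices of lengths
$1,2,3,4$. Send one point of the pair towards $x=\infty$, so that the other
goes towards $x=0$. The first point places its slices as far to the right as
it can, and what it leaves is exactly the set of slices of the second:
$$
\begin{array}{l|ccccccc}
\mbox{columns}&1&3&4&4&4&3&1\\ \hline
\mbox{first point}&0&0&0&2&4&3&1\\
\mbox{second point}&1&3&4&2&0&0&0
\end{array}
$$
The leading term of the $20\times20$ determinant is therefore a product of
determinants of interpolation problems in one variable. It is not zero, and
the curve does not exist.

The fit is not an accident of small numbers. The column heights at each end
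of a parallelogram are irregular, since they come from rounding. But for the
right slope the two ends are complementary, and their irregularities cancel.
This is Theorem~\ref{par}. It has three consequences, stated precisely in
Theorem~\ref{main}. Write $e$ for the number of sections minus the number of
conditions.
\begin{itemize}
\item \emph{The plane.} The forms of degree $3h+c$ with multiplicities
$(h+c,h^8,m^s)$ at general points, $m\le 2h$, make up a space of dimension
$\max(e,0)$, provided $e\ne1$. For instance no curve of degree $264$ has ten
general points of multiplicities $(94,85^8,55)$; here $e=0$.
\item \emph{Abelian surfaces.} An even number of general points of the same
multiplicity imposes conditions of maximal rank on every multiple of a general
polarization. There is no exception. The statement includes two points, and it
is false for one (Remark~\ref{sharp}).
\item \emph{K3 surfaces.} If $H$ is a general primitive polarization of degree
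divisible by $4$, any number of general points of the same multiplicity imposes
conditions of maximal rank on $|kH|$, provided $e\le1-k$ or $e\ge k+3$.
\end{itemize}

The first statement is a case of the
Segre--Harbourne--Gimigliano--Hirschowitz (SHGH) conjecture; see [CM]. Nagata's
conjecture, which follows from it, was recently proved by OpenAI [O]; see also
Tevelev's account [T]. Irrational Seshadri constants were found on blow-ups of
the plane by Laface and Ugaglia [LU] and in [MMSZ], using dihedral quotients,
and on K3 surfaces of degree two by Rollenske [R]. These results are
asymptotic. Even together with vanishing theorems, they leave undecided a range
of values of $e$ which grows with the multiplicity. Our plane systems cross the
same kind of frontier: they go from non-empty to empty along the quadric
$sm^2=4hc$, which has irrational slopes already for ten points. We compute
their dimension on both sides of it, for all values of $e$ but one.

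The closest exact result is due to Zahariuc [Z], who also uses elliptic ruled
surfaces. He allows arbitrary multiplicities, on the \emph{primitive} systems
of K3 and abelian surfaces and on the Du Val systems of the plane, which have
degree one on the cubic through the first nine points. We need equal
multiplicities, but we allow all multiples of the polarization, and our plane
systems have degree $2c$ on that cubic. The conjecture for K3 surfaces is in
[DL1]; its homogeneous case with $4^u9^v$ points is reduced to the case of one
point in [DL2].

Several ingredients are borrowed. The degeneration of theta functions to a
polygon with an adjustable slope is the main idea of [O], where the polygon is
a triangle. Spending the slices of a fat point in an order dictated by the
linear system is the differential Horace method of Alexander and Hirschowitz
[AH], in the form with several slices given by Evain [E]. Isolating an extremal
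term in a Laplace expansion is the method of Dumnicki and Jarnicki [D, DJ].
What we add is the exact cancellation between the two ends of a parallelogram,
together with the fact that it holds for symmetric points, so that it descends
to quotients.

We do not prove the SHGH conjecture in general, nor for ten points of equal
multiplicity. The values of $e$ excluded above also remain open here.

Section~\ref{profiles} introduces the combinatorial objects.
Section~\ref{det} contains the computation of the determinant.
Section~\ref{theorem} states the results and proves them.

\section{Profiles}
\label{profiles}

Fix two integers $m\ge1$ and $s\ge1$, and put $U=s(m+1)$. A union of $s$ fat
points of multiplicity $m$ on a smooth surface has length $N=Um/2$.

\subsection{Definition of profiles}

\begin{defi}
A \emph{profile} is a function $\lambda:\ZZ\to\NN$ with finite support. We
attach to it the vector space
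$$W(\lambda)=\bigoplus_{a\in\ZZ}W_a\subset\CC[x^{\pm1},v],\qquad
W_a=\{x^af(v):\ \deg f<\lambda(a)\}.$$
For a finite set $S\subset\ZZ^2$, let $V(S)$ be the span of the monomials
$x^ay^j$, $(a,j)\in S$. The \emph{profile of $S$} is the function
$a\mapsto\#\{j:(a,j)\in S\}$.
\end{defi}

Shifting the index $a$ multiplies these spaces by a power of $x$. This has no
effect on interpolation at points with $x\ne0$.

\subsection{Slices of fat points. Balanced profiles}

The staircase of a fat point of multiplicity $m$ has slices of lengths
$1,\dots,m$. We add an empty slice. The slices of $s$ such points then form the
multiset $M$ in which each of $0,1,\dots,m$ occurs $s$ times. It has $U$
elements and sum $N$, and it is invariant under $\ell\mapsto m-\ell$. Exactly
$s(m-k)$ of its elements exceed $k$. Hence, for $n\le U$, the sum of its $n$
largest elements is
$$g(n)=\sum_{k=0}^{m-1}\min\big(n,s(m-k)\big).$$

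\begin{defi}
\label{bal}
A profile $\lambda$ is \emph{balanced} if there is a sub-multiset
$\{\ell_1,\dots,\ell_w\}$ of $M$, possibly empty, such that, after a shift of
the index, $\lambda$ vanishes outside $[1,U+w]$ and
$$\big(\lambda(1),\dots,\lambda(U+w)\big)=
\big(m-\ell_1,\dots,m-\ell_w,\ \underbrace{m,\dots,m}_{U-w},\
\ell_1,\dots,\ell_w\big).$$
In that case $\dim W(\lambda)=Um=2N$.
\end{defi}

\begin{defi}
\label{crit}
Let $n\ge m+1$ be an integer and $\alpha=U/n$. A \emph{critical parallelogram
with $n$ rows} is a set
$$S=\{(a,j)\in\ZZ^2:\ j_0\le j<j_0+n,\ \ \beta\le a-\alpha j<\beta+\alpha m\},$$
where $j_0\in\ZZ$ and $\beta\in\RR$.
\end{defi}

\begin{lm}
\label{isbal}
The profile $\lambda$ of a critical parallelogram is balanced.
\end{lm}

\begin{proof}
We may take $j_0=0$. Put $j(a)=\lfloor(a-\beta)/\alpha\rfloor$. The condition
on $a-\alpha j$ is equivalent to $j(a)-m<j\le j(a)$. The function $j(a)$ is
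non-decreasing and satisfies $j(a+U)=j(a)+n$. It takes each value at most
$\lceil\alpha\rceil\le s$ times.

Shift the index so that $1$ is the least $a$ with $j(a)\ge0$. For
$1\le a\le U$ we then have $0\le j(a)\le n-1$. Counting the admissible $j$ in
$[0,n-1]$ gives
$$\lambda(a)=\min(j(a)+1,\,m),\qquad
\lambda(a+U)=\max(m-1-j(a),\,0)=m-\lambda(a).$$
All other columns are empty, because $j(a)<0$ for $a\le0$ and $j(a)\ge2n$ for
$a>2U$. Let $w$ be the number of $a\in[1,U]$ with $j(a)\le m-2$, and put
$\ell_a=m-1-j(a)$ for $1\le a\le w$. These numbers lie in $[1,m-1]$, and none
occurs more than $s$ times.
\end{proof}

\section{Slices and determinants}
\label{det}

\begin{prop}
\label{twoends}
Let $\lambda$ be a balanced profile. For $\tau>0$, let $Z_\tau$ be the union of
the fat points of multiplicity $m$ at the $2s$ points
$$(x,v)=(\tau l,\,1)\quad\mbox{and}\quad(x,v)=\big((\tau l)^{-1},\,-1\big),
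\qquad l=1,\dots,s.$$
For all large $\tau$, the restriction
$W(\lambda)\to H^0(\mathcal O_{Z_\tau})$ is bijective.
\end{prop}

The determinant of this map is a Laurent polynomial in $\tau$, and we shall
find its leading term. Write $F\in W(\lambda)$ as $\sum_kF_k(x)(v-1)^k$. It has
multiplicity at least $m$ at the first $s$ points if and only if it is killed
by the $N$ linear forms
$$\varphi_{k,l,i}(F)=\big((x\partial_x)^iF_k\big)(\tau l),\qquad
0\le k<m,\quad 1\le l\le s,\quad 0\le i<m-k.$$
Let $\delta_{a,k}\in W_a^*$ send $x^af(v)$ to the coefficient of $(v-1)^k$
in $f$. Then
\begin{equation}
\label{phi}
\varphi_{k,l,i}=\sum_a\tau^a\,a^il^a\,\delta_{a,k}.
\end{equation}
The exterior power $\bigwedge^NW(\lambda)^*$ is the direct sum of the spaces
$\bigotimes_a\bigwedge^{p(a)}W_a^*$, where $p$ runs over the profiles with
$p\le\lambda$ and $\sum_ap(a)=N$. Put $|p|=\sum_aa\,p(a)$. By (\ref{phi}), the
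exterior product of all the $\varphi_{k,l,i}$ decomposes as
$\sum_p\tau^{|p|}\omega_p$, with $\omega_p$ independent of $\tau$.

We say that $p$ is \emph{made of slices} if its non-zero values, counted with
multiplicity, are the non-zero elements of $M$.

\begin{lm}
\label{slices}
{\rm(i)} If $\omega_p\ne0$, then $\sum_{a\in A}p(a)\le g(\#A)$ for every set
$A$ of at most $U$ indices.

{\rm(ii)} If $p$ is made of slices, then $\omega_p$ is a non-zero multiple of
$\bigotimes_a(\delta_{a,0}\wedge\dots\wedge\delta_{a,p(a)-1})$.
\end{lm}

\begin{proof}
Set $\tau=1$ and fix $k$. By (\ref{phi}), the exterior product of the $s(m-k)$
forms $\varphi_{k,l,i}$ is
$$\sum_{\#A_k=s(m-k)}\det\big(a^il^a\big)_{a\in A_k,\,(l,i)}\
\bigwedge_{a\in A_k}\delta_{a,k}.$$
None of these determinants vanishes. Otherwise a non-zero real Laurent
polynomial with at most $s(m-k)$ terms would vanish to order $m-k$ at
$1,\dots,s$, contrary to Descartes' rule of signs.

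Thus $\omega_p$ is a sum of terms indexed by the families $(A_0,\dots,A_{m-1})$
with $\#A_k=s(m-k)$ in which each index $a$ occurs exactly $p(a)$ times. For
such a family,
$$\sum_{a\in A}p(a)=\sum_k\#(A\cap A_k)\le\sum_k\min(\#A,\#A_k)=g(\#A),$$
which proves (i). If $p$ is made of slices, apply this to $A=\{a:p(a)>k\}$. This
set has $s(m-k)$ elements and gives equality. Hence $\#(A\cap A_k)=s(m-k)$, that
is, $A_k=\{a:p(a)>k\}$. So there is exactly one family, and it gives the term
described in (ii).
\end{proof}

With the notation of Definition~\ref{bal}, define a profile $p^*\le\lambda$ as
follows. It vanishes outside $[w+1,U+w]$. It equals $\lambda$ on $[U+1,U+w]$,
where it takes the values $\ell_1,\dots,\ell_w$. On $[w+1,U]$ it lists the
remaining $U-w$ elements of $M$ in non-decreasing order.

\begin{lm}
\label{greedy}
Both $p^*$ and $\lambda-p^*$ are made of slices. If $\omega_p\neq0$ and
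$p\ne p^*$, then $|p|<|p^*|$.
\end{lm}

\begin{proof}
The values of $p^*$ on $[w+1,U+w]$ are the elements of $M$. The profile
$\lambda-p^*$ vanishes outside $[1,U]$, and its values there are the numbers
$m-\ell$ for $\ell\in M$. These again form $M$.

Suppose $\omega_p\ne0$. We claim that, for every $b\ge1$,
\begin{equation}
\label{tails}
\sum_{a\ge b}p(a)\le\sum_{a\ge b}p^*(a).
\end{equation}
For $b\le w$ the right side is $N$. For $b>U$ we use $p\le\lambda=p^*$ on
$[b,\infty)$. Let $w<b\le U$, and put
$$A=[b,U]\cup\{a>U:\ p^*(a)>p^*(b)\}.$$
The values of $p^*$ are at least $p^*(b)$ on $A$ and at most $p^*(b)$ elsewhere.
So $\sum_Ap^*=g(\#A)\ge\sum_Ap$ by Lemma~\ref{slices}(i). The other indices
$a\ge b$ exceed $U$, and there $p\le\lambda=p^*$. This proves (\ref{tails}).

The sum over $b\ge1$ of the left side of (\ref{tails}) is $|p|$, and likewise
on the right. Hence $|p|\le|p^*|$. Equality forces equality in (\ref{tails})
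for every $b$, and then $p=p^*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{twoends}]
Treat the second group of points in the same way, replacing $\tau l$ by its
inverse and $\delta_{a,k}$ by the coefficient $\delta'_{a,k}$ of $(v+1)^k$. The
exterior product of its conditions is $\sum_p\tau^{-|p|}\omega'_p$, and
Lemma~\ref{slices} holds for the $\omega'_p$ with the same proof. The
determinant of the $2N$ conditions is
$$\sum_p\tau^{2|p|-|\lambda|}\ \omega_p\wedge\omega'_{\lambda-p}.$$
By Lemma~\ref{greedy}, the coefficient of $\tau^{2|p^*|-|\lambda|}$ is the
single term $\omega_{p^*}\wedge\omega'_{\lambda-p^*}$. By
Lemma~\ref{slices}(ii), it is a non-zero multiple of
$$\bigotimes_a\big(\delta_{a,0}\wedge\dots\wedge\delta_{a,p^*(a)-1}\wedge
\delta'_{a,0}\wedge\dots\wedge\delta'_{a,\lambda(a)-p^*(a)-1}\big).$$
No factor vanishes, since a polynomial of degree less than $\lambda(a)$ which
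is divisible by $(v-1)^{p^*(a)}(v+1)^{\lambda(a)-p^*(a)}$ is zero. So the
determinant is a non-zero Laurent polynomial in $\tau$.
\end{proof}

\section{The theorem}
\label{theorem}

Dimensions below are dimensions of vector spaces. The word ``general'' refers
to a dense Zariski open set of the relevant parameter space, which may depend
on the numerical data.

\begin{thm}
\label{main}
Let $m$ and $s$ be positive integers.

{\rm(a)} Let $h$ and $c$ be positive integers with $m\le2h$, and put
$e=c(2h+1)+1-s\binom{m+1}2$. Consider the ternary forms of degree $3h+c$ having,
at $s+9$ general points of $\PP^2$, multiplicity at least $h+c$ at one point, at
least $h$ at eight points and at least $m$ at the other $s$. If $e\ne1$, they
make up a space of the expected dimension $\max(e,0)$.

{\rm(b)} Let $k$ and $d$ be positive integers, and let $(A,L)$ be a general
abelian surface with an ample line bundle of type $(k,kd)$. The sections of $L$
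with multiplicity at least $m$ at $2s$ general points make up a space of the
expected dimension $\max\big(k^2d-sm(m+1),0\big)$.

{\rm(c)} Let $k$ and $d$ be positive integers, let $(X,H)$ be a general
primitively polarized K3 surface of degree $4d$, and put
$e=2dk^2+2-s\binom{m+1}2$. If $e\le1-k$ or $e\ge k+3$, the sections of $kH$ with
multiplicity at least $m$ at $s$ general points make up a space of the expected
dimension $\max(e,0)$.
\end{thm}

All three parts come from one statement on the torus $T=(\CC^*)^2$. Let
$\iota(x,y)=(x^{-1},y^{-1})$.

\begin{thm}
\label{par}
Let $S$ be a critical parallelogram. There are points $P_1,\dots,P_s$ of $T$
such that the $2s$ points $P_l,\iota P_l$ are distinct and such that, if $Z$ is
the union of the fat points of multiplicity $m$ at these $2s$ points, the
restriction $V(S)\to H^0(\mathcal O_Z)$ is bijective.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
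We begin with an argument common to the three parts. Take finitely many
distinct cosets $C$ of a subgroup of $\ZZ^2$, and a real polynomial $Q(a,j)$ of
degree two whose quadratic part is positive definite on the real span of that
subgroup. For $0<t<1$, let $\mathcal V_t$ be the space of holomorphic functions
on $T$ with basis
$$\theta_C=\sum_{(a,j)\in C}t^{\,Q(a,j)-\min_CQ}\ x^ay^j.$$
Call the points of $C$ where $Q$ is minimal its \emph{leading exponents}. As
$t\to0$, the function $\theta_C$ tends to the sum of the corresponding
monomials, uniformly on compact sets, hence with all its derivatives. These
limits are linearly independent, having disjoint supports. Let $S$ and $Z$ be
as in Theorem~\ref{par}. Since a non-zero minor stays non-zero under a small
perturbation, the following holds for small $t$.
\begin{itemize}
\item[(I)] If all leading exponents lie in $S$, then
$\mathcal V_t\to H^0(\mathcal O_Z)$ is injective.
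\item[(S)] If each point of $S$ is the unique leading exponent of one of the
cosets, then $\mathcal V_t\to H^0(\mathcal O_Z)$ is surjective.
\end{itemize}
Suppose moreover that $\iota$ preserves $\mathcal V_t$, and let
$\mathcal V_t^+$ be the space of invariants. The restriction map is
equivariant, so it remains injective, or surjective, on invariants. Thus (I)
and (S) also hold for the restriction of $\mathcal V_t^+$ to the $s$ fat points
at $P_1,\dots,P_s$.

\medskip\noindent
\emph{Part} (a). Put $n=2h+1\ge m+1$ and $\alpha=U/n$. For $0<t<1$, put
$q=t^{4c}$ and $\xi=t^{-4c\alpha}$. Let $\Sigma$ be the quotient of
$\CC^*\times\PP^1$ by $(x,y)\mapsto(qx,\xi y)$. It is a ruled surface over the
elliptic curve $E=\CC^*/q^\ZZ$, with two disjoint sections $D_0=\{y=0\}$ and
$D_\infty=\{y=\infty\}$ of square zero.

The involution $\iota$ acts on $\Sigma$ and exchanges $D_0$ and $D_\infty$. It
has eight fixed points, two over each $2$-torsion point of $E$. So
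$\Sigma/\iota$ has eight ordinary double points. Let $Y$ be its minimal
resolution, $D\subset Y$ the image of $D_0$, and $F$ the class of a fibre of
$Y\to E/\pm1=\PP^1$. The invariant form $dx\wedge dy/xy$ shows that $-K_Y=D$.
Since $D$ is irreducible with $D^2=0$, the class $-K_Y$ is nef and $K_Y^2=0$.

The general fibre of $Y\to\PP^1$ is rational. Contracting eight curves in the
fibres, we reach a Hirzebruch surface $\FF_\nu$. By adjunction $Y$ has no smooth
rational curve of square less than $-2$, so $\nu\le2$. There are two choices for
the last contraction, and they give values of $\nu$ differing by one. We may
therefore take $\nu=1$. This presents $Y$ as an iterated blow-up of $\PP^2$ at
nine points, with line class $\Lambda$, total exceptional classes
$E_0,\dots,E_8$, and $F=\Lambda-E_0$. Hence
$$hD+cF=(3h+c)\Lambda-(h+c)E_0-h(E_1+\dots+E_8).$$

The sections of $hD+cF$ are the $\iota$-invariant meromorphic functions on
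$\Sigma$ with poles bounded by $h(D_0+D_\infty)+2cF_1$, where $F_1$ is the fibre
over $x=1$. Multiply them by
$$\Theta(x)=\Big((x-2+x^{-1})\prod_{i\ge1}(1-q^ix)^2(1-q^ix^{-1})^2\Big)^c.$$
This function vanishes exactly on $q^\ZZ$, to order $2c$. It satisfies
$\Theta(x^{-1})=\Theta(x)$ and $\Theta(qx)=q^{-c}x^{-2c}\Theta(x)$. The sections
become the $\iota$-invariant holomorphic functions
$G=\sum_{a\in\ZZ,\,|j|\le h}G_{a,j}x^ay^j$ on $T$ such that
$G(qx,\xi y)=q^{-c}x^{-2c}G(x,y)$. This equation reads
$$G_{a+2c,j}=q^{a+c}\xi^j\,G_{a,j}
=t^{(a+2c-\alpha j)^2-(a-\alpha j)^2}\,G_{a,j}.$$
So $H^0(Y,hD+cF)=\mathcal V_t^+$, where we take $Q=(a-\alpha j)^2$ and the
cosets of $2c\ZZ\oplus0$ contained in $|j|\le h$. Among these $2c(2h+1)$ cosets,
exactly two are fixed by $-1$, so $\dim\mathcal V_t^+=c(2h+1)+1$. This number
equals $\binom{3h+c+2}2-\binom{h+c+1}2-8\binom{h+1}2$. Thus $e$ is indeed the
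number of coefficients minus the number of conditions.

The leading exponents are the $(a,j)$ with $|j|\le h$ and $|a-\alpha j|\le c$.
Those with $|a-\alpha j|<c$ are the unique ones in their cosets.

If $e\le0$, then $2cn<Um$, that is, $2c<\alpha m$. The interval $[-c,c]$ lies in
a half-open interval of length $\alpha m$, so (I) applies to a critical
parallelogram with rows $-h,\dots,h$. If $e\ge2$, then $2c>\alpha m$. The
interval $(-c,c)$ contains a half-open interval of length $\alpha m$, so (S)
applies.

For small $t$, the $2s$ points $P_l,\iota P_l$ have distinct images in $\Sigma$.
They give $s$ distinct points of $Y$, near which $T\to\Sigma/\iota$ is a local
isomorphism, and the multiplicity of a section there is that of the
corresponding function $G$. So the sections of $hD+cF$ with multiplicity at
least $m$ at these points make up a space of dimension $\max(e,0)$.

The iterated blow-ups of $\PP^2$ at $s+9$ points form a smooth family over an
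irreducible base, and it contains the blow-ups at distinct points. By
semicontinuity, the dimension at general points is at most $\max(e,0)$. The
opposite inequality is the count of conditions.

\medskip\noindent
\emph{Part} (b). We use the classical description of theta functions
[BL, Chapters 3 and 8]. Let $\Delta={\rm diag}(d_1,d_2)$ with $d_1\mid d_2$, and
let $\Omega$ be a symmetric $2\times2$ matrix with positive definite imaginary
part. The series
\begin{equation}
\label{theta}
\sum_{u\in C}\exp\big(\pi i\,{}^tu\,\Omega u+2\pi i\,{}^tu\,z\big),
\qquad C\in\ZZ^2/\Delta\ZZ^2,
\end{equation}
form a basis of the sections of an ample line bundle of type $(d_1,d_2)$ on
$\CC^2/(\ZZ^2+\Omega\Delta\ZZ^2)$.

Take all the cosets of $\Delta\ZZ^2$, and any $Q$ with positive definite
quadratic part, of matrix $B$. Put $\Omega=\frac i\pi\log(1/t)\,B$ and
$(x,y)=(e^{2\pi iz_1},e^{2\pi iz_2})$. Up to constant factors, and a translation
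of $z$ which accounts for the linear part of $Q$, the series (\ref{theta}) are
the $\theta_C$. So $\mathcal V_t$ is the space of sections of a line bundle of
type $(d_1,d_2)$ on an abelian surface $A_t$, which is a quotient of $T$. The
moduli of the non-trivial periods go to $0$ or $\infty$, in at least one
coordinate, as $t\to0$. Hence a fixed finite subset of $T$ injects into $A_t$
for small $t$.

Now let $(d_1,d_2)=(k,kd)$, $n=\max(kd,m+1)$ and $\alpha=U/n$. Choose an
irrational number $\beta$, and put
$$Q=\Big(a-\alpha j-\beta-\frac k2\Big)^2+k^2\Big(j-\frac{kd-1}2\Big)^2.$$
In each row of a coset, the minimum of the first term is less than $k^2/4$, and
it is attained once because $\alpha$ is rational and $\beta$ is not. The second
term is smallest on the row with $0\le j<kd$, and is larger by at least $k^2$ on
the other rows of the coset. So every coset has a unique leading exponent, and
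these exponents form the set
$$S'=\{(a,j):\ 0\le j<kd,\ \ \beta\le a-\alpha j<\beta+k\}.$$

Let $S$ be the critical parallelogram with $n$ rows, $j_0=0$ and the same
$\beta$. If $k\le\alpha m$, then $S'\subset S$ and (I) applies. Suppose
$k>\alpha m$. Then $n=kd$, since otherwise $\alpha=s$ and
$k\le kd\le m\le\alpha m$. So $S'\supset S$ and (S) applies.

In both cases we have found an abelian surface, a line bundle of type $(k,kd)$
and $2s$ distinct points for which the restriction map has maximal rank. This
is a Zariski open condition. The moduli space of polarized abelian surfaces of a
given type is irreducible, and two line bundles defining the same polarization
are translates of each other [BL]. This proves (b).

\medskip\noindent
\emph{Part} (c). Use the construction of (b) with $(d_1,d_2)=(2k,2kd)$ and
$Q=(a-\alpha j)^2+2k^2j^2$, where $\alpha$ is chosen below. The factor of
automorphy of (\ref{theta}) is then the $2k$-th power of the one attached to
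$2k\Omega$ and ${\rm diag}(1,d)$. The latter defines a symmetric line bundle
$L_1$ of type $(1,d)$ on $A_t$.

The involution acts trivially on the fibres of $L_1^2$ at the fixed points. So
$L_1^2$ descends to a nef line bundle $H_t$ on the Kummer K3 surface $X_t$, with
$H_t^2=4d$ and $H^0(X_t,kH_t)=\mathcal V_t^+$. The class of $H_t$ is the image
of that of $L_1$ under the natural map $H^2(A_t,\ZZ)\to H^2(X_t,\ZZ)$. This map
is a primitive embedding [BHPV, Chapter VIII], so $H_t$ is primitive. Such a
pair $(X_t,H_t)$ deforms to primitively polarized K3 surfaces of degree $4d$,
and their moduli space is irreducible [Hu, Chapters 5 and 6]. Since
$h^0(kH)=2dk^2+2$ on all these surfaces, it suffices by semicontinuity to verify
(I) when $e\le1-k$, and (S) when $e\ge k+3$.

Comparing the two terms of $Q$ as in (b), we see that all leading exponents
satisfy $|j|\le kd$ and $|a-\alpha j|\le k$. Every $(a,j)$ with $|j|<kd$ and
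$|a-\alpha j|<k$ is the unique leading exponent of its coset.

If $e\le1-k$, then $2k(2kd+1)<Um$. Take $n=\max(2kd+1,m+1)$ and $\alpha=U/n$. We
have $2k<\alpha m$: for $n=2kd+1$ this is the inequality just written, and
otherwise $\alpha=s$ and $m>2k$. So (I) applies.

If $e\ge k+3$, take $n=2kd-1$ and $\alpha=U/n$. Then $2kn>Um$, that is,
$2k>\alpha m$. Also $n(n+1)\ge2kn>m(m+1)$, so $n\ge m+1$. Hence (S) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{par}]
Let $\lambda$ be the profile of $S$. It is balanced by Lemma~\ref{isbal}. Fix
$\tau$ as in Proposition~\ref{twoends}. A non-empty column of $S$ consists of
$\lambda(a)$ consecutive points, starting at some $(a,j_a)$. So, for
$\varepsilon>0$, the functions
$$x^ay^{j_a}\Big(\frac{y-1}\varepsilon\Big)^i,\qquad 0\le i<\lambda(a),$$
form a basis of $V(S)$. Substitute $y=e^{\varepsilon v}$. As $\varepsilon\to0$,
these functions tend to the basis $x^av^i$ of $W(\lambda)$, uniformly on compact
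subsets of $\CC^*\times\CC$. Hence, for small $\varepsilon$, their restrictions
to $Z_\tau$ form a basis of $H^0(\mathcal O_{Z_\tau})$.

The map $(x,v)\mapsto(x,e^{\varepsilon v})$ is a local isomorphism, so it
carries fat points to fat points of the same multiplicity. It sends the support
of $Z_\tau$ to the $2s$ distinct points $P_l=(\tau l,e^\varepsilon)$ and
$\iota P_l=((\tau l)^{-1},e^{-\varepsilon})$.
\end{proof}

\begin{rem}
\label{sharp}
Some restrictions in Theorem~\ref{main} are necessary.

Part (b) fails for a single point. A general principally polarized abelian
surface $(A,\Theta)$ carries a curve numerically equivalent to $4\Theta$ with a
point of multiplicity $6$ [St]. Translate it to a given point, take it $b$
times, and add a curve of the complementary ample class. This gives a member of
$|(4b+2)\Theta|$ with multiplicity at least $6b$ at that point. Yet
$(4b+2)^2<\binom{6b+1}2$ for $b\ge7$.

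In part (c), the bound $e\le1-k$ cannot be replaced by $e\le2-k$. On a quartic
surface, $k$ times a tangent plane section has a point of multiplicity $2k$. For
$d=s=1$ and $m=2k$ we have $e=2-k$, so this system is special for $k\ge2$.
\end{rem}

\section*{Bibliography}
\begingroup
\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

[AH]: Alexander J. and Hirschowitz A., An asymptotic vanishing theorem for
generic unions of multiple points, Invent. Math. 140 (2000), 303--325.

[BHPV]: Barth W., Hulek K., Peters C. and Van de Ven A., Compact complex
surfaces, second edition, Springer, 2004.

[BL]: Birkenhake C. and Lange H., Complex abelian varieties, second edition,
Springer, 2004.

[CM]: Ciliberto C. and Miranda R., The Segre and Harbourne--Hirschowitz
conjectures, in Applications of algebraic geometry to coding theory, physics
and computation, Kluwer, 2001, 37--51.

[D]: Dumnicki M., Cutting diagram method for systems of plane curves with base
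points, Ann. Polon. Math. 90 (2007), 131--143.

[DJ]: Dumnicki M. and Jarnicki W., New effective bounds on the dimension of a
linear system in $\PP^2$, J. Symbolic Comput. 42 (2007), 621--635.

[DL1]: De Volder C. and Laface A., Linear systems on generic K3 surfaces,
arXiv:math/0309073.

[DL2]: De Volder C. and Laface A., Degeneration of linear systems through fat
points on K3 surfaces, arXiv:math/0310219.

[E]: Evain L., Dimension des syst\`emes lin\'eaires: une approche
diff\'erentielle et combinatoire, arXiv preprint, September 1997.

[Hu]: Huybrechts D., Lectures on K3 surfaces, Cambridge University Press, 2016.

[LU]: Laface A. and Ugaglia L., Irrational Seshadri constants from dihedral
orbits, arXiv:2609.26521.

[MMSZ]: Malara G., Merta \L., Szpond J. and Zieli\'nski M., Dihedral reflections
and an infinite series of irrational Seshadri constants, arXiv:2610.01783.

[O]: OpenAI, Nagata's conjecture for plane curves, preprint, September 2026,
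github.com/openai/math.

[R]: Rollenske S., Transforming local positivity: from minimal valuations to
irrational Seshadri constants, arXiv:2611.18289.

[St]: Steffens A., Remarks on Seshadri constants, Math. Z. 227 (1998), 505--510.

[T]: Tevelev J., On OpenAI's proof of the Nagata conjecture, arXiv:2610.30050.

[Z]: Zahariuc A., Interpolation of fat points on K3 and abelian surfaces,
arXiv:2312.12092.

\endgroup
\end{document}
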